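# The Hitchin metric of a closed Riemann surface: the Gaiotto–Moore–Neitzke equations and the Ooguri–Vafa model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two conjectures of Gaiotto, Moore and Neitzke for $SL_2(\mathbb C)$ Higgs bundles with large Higgs field on a closed Riemann surface. Over the regular locus, the Hitchin metric is given exactly by their integral equations. Near a generic point of the discriminant, it is exponentially close to a generalized Ooguri–Vafa metric, uniformly up to and including the singular points of the singular fibres.

## 1. Introduction

Gaiotto, Moore and Neitzke [GMN1, GMN2, N] conjectured that the Hitchin metric is determined by an integral equation whose data are the saddle connections and cylinders of a quadratic differential. They also predicted that the Ooguri–Vafa metric is its local model near the generic singular fibre [N, §7]. This second conjecture motivates Tulli's paper [T], where it is left open.

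The best previous results known to me are as follows.

* **Regular locus.** Convergence to the semiflat metric was proved by Mazzeo–Swoboda–Weiss–Witt [MSWW]. Exponential convergence is due to Dumas–Neitzke [DN], Fredrickson [F] and Mochizuki [Mo2]. Rates in terms of the shortest saddle connection appear in [DN] on the Hitchin section and, with an auxiliary correction term, in [Mo3]. See [Ca] for four-dimensional moduli spaces.
* **Integral equations.** On punctured surfaces, Holdt [Ho] showed that Fock–Goncharov coordinates satisfy the equation up to unimodular constants on a generic subset. He left open the identification of the resulting metric with Hitchin's. His method needs punctures.
* **Singular fibres.** Tulli [T] realized the Ooguri–Vafa space by framed wild harmonic bundles, and Nackan [Na] identified its symplectic form with a regularized Atiyah–Bott form. Fredrickson–Zimet [FZ] constructed the higher-dimensional models. He–Horn–Li [HHL] proved semiflat asymptotics on subintegrable systems inside the singular locus. Huang–Wang–Xu [HWX] treated the special Kähler metric near the discriminant.

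### Notation

Let $C$ be a closed Riemann surface of genus at least $2$. Let $\mathcal M$ be the moduli space of stable $SL_2(\mathbb C)$ Higgs bundles $(E,\varphi)$. Write $\varphi^2=q\cdot\mathrm{Id}$, and let $\mathcal M_U$ be the part where $q\in U$. For $R>0$, the harmonic metric of $(E,R\varphi)$ and its Chern connection $D$ give flat connections
$$\nabla_\zeta=D+R\zeta^{-1}\varphi+R\zeta\varphi^\dagger,\qquad \zeta\in\mathbb C^* .$$
Let $\varpi_R(\zeta)$ be the pullback of the Atiyah–Bott–Goldman form $\Omega_G=\int_C\operatorname{tr}(\cdot\wedge\cdot)$. By [Hi], up to a universal real factor,
$$\varpi_R(\zeta)=-\tfrac{i}{2\zeta}(\omega_1+i\omega_2)+\omega_3-\tfrac{i\zeta}{2}(\omega_1-i\omega_2).\tag{1.1}$$
Here the $\omega_j$ are the Kähler forms of $g_R$, the Hitchin metric pulled back by $\varphi\mapsto R\varphi$. We normalize all other metrics by the same rule.

Suppose $q$ has simple zeros. Let $\Sigma$ be the spectral curve $\lambda^2=q$, with involution $\sigma$ and ramification set $\mathcal P$. Put
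$$\Lambda=H_1(\Sigma,\mathcal P;\mathbb Z)/(1+\sigma),\quad \hat\gamma=\gamma-\sigma\gamma,\quad Z_\gamma=\int_{\hat\gamma}\lambda,\quad \langle\gamma,\gamma'\rangle=\hat\gamma\cdot\hat\gamma'.$$
For a family of characters $Y:\Lambda\to\mathbb C^*$, set
$$\Omega(Y)=\sum_i d\log Y_{\gamma_i}\wedge d\log Y_{\gamma^i},$$
where $\gamma_i,\gamma^i$ is a symplectic basis of $\Lambda\otimes\mathbb Q$.

Let $E_+\to\Sigma$ be the $\lambda$-eigenline bundle. Dividing by its counterpart on the Hitchin section gives a flat unitary line bundle, whose holonomy along $\hat\gamma$ we call $e^{i\theta_\gamma}$. Then $(q,\theta)$ are local coordinates on $\mathcal M$. The semiflat metric $g_R^{\rm sf}$ corresponds to $\Omega(Y^{\rm sf})$, where
$$Y^{\rm sf}_\gamma=e^{i\theta_\gamma}\mathcal E(Z_\gamma),\qquad \mathcal E(Z)=\exp\big(-R(Z/\zeta+\zeta\bar Z)\big).$$

Call $q_*$ *generic* if $Z_\gamma$ and $Z_{\gamma'}$ are $\mathbb R$-dependent only when $\gamma,\gamma'$ are dependent in $\Lambda\otimes\mathbb Q$. Almost every $q_*$ is generic, since no nonzero real combination of periods is constant.

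Each saddle connection of $q_*$ with distinct endpoints, and each core of a maximal cylinder, lifts to two opposite classes $\pm\beta\in\Lambda$. Let $\mathcal S$ be the family of these classes, with repetitions. Put
$$F_\beta(y)=\log(1+y)\ \text{ for a saddle connection},\qquad F_\beta(y)=-2\log(1-y)\ \text{ for a cylinder}.$$
Let $\ell_\beta=\mathbb R_+Z_\beta(q_*)$, and let $l_\beta=|Z_\beta(q_*)|/2$ be the flat length. In these conventions the Gaiotto–Moore–Neitzke equation is
$$Y_\gamma(\zeta)=Y^{\rm sf}_\gamma(\zeta)\exp\sum_{\beta\in\mathcal S}\langle\gamma,\beta\rangle I_\beta(\zeta),\qquad I_\beta(\zeta)=\frac1{4\pi i}\int_{\ell_\beta}\frac{d\zeta'}{\zeta'}\,\frac{\zeta'+\zeta}{\zeta'-\zeta}\,F_\beta(Y_\beta(\zeta')).\tag{1.2}$$
We keep $\mathcal S$ and the rays fixed while $q$ varies near $q_*$ in $Y^{\rm sf}$. This gives meaning to derivatives in $q$, and it covers non-generic $q$ as well.

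### Results

**Theorem A.** *Let $\mathcal K$ be a compact set of differentials with simple zeros. There are $R_0,\eta>0$ such that the following holds for $R\ge R_0$, every generic $q_*\in\mathcal K$, and $U=\{|q-q_*|<\eta\}$.*

1. *Iterating (1.2) from $Y^{\rm sf}$ converges to a solution $Y$, real analytic in $(q,\theta)$.*
2. *There is a fibre-preserving diffeomorphism $\Phi_R$ of $\mathcal M_U$, independent of $q_*$ and exponentially close to the identity, such that*
$$\varpi_R(\zeta)=\Phi_R^*\,\Omega(Y(\zeta))\qquad\text{for all }\zeta\notin\textstyle\bigcup_\beta\ell_\beta .$$

The map $\Phi_R$ is given explicitly in (4.2).

**Corollary B.** *Let $l=l(q)$ be the length of the shortest saddle connection. For some $k$, uniformly over $\mathcal K$,*
$$|g_R-g^{\rm sf}_R|=O(R^ke^{-4Rl}).$$
*On the Hitchin section, normalize so that $g_R^{\rm sf}=R^2\sum\operatorname{Im}\tau_{ij}\,dZ_{\gamma_i}d\bar Z_{\gamma_j}$, where $\tau_{ij}=\partial Z_{\gamma^i}/\partial Z_{\gamma_j}$. There*
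$$g_R-g_R^{\rm sf}=-\frac{R^2}{\pi}\sum_{s}K_0(4Rl_s)\,|dZ_s|^2+O(R^ke^{-8Rl}),$$
*where $s$ runs over the saddle connections of length $l_s<2l$. In particular, the exponent $4l$ is sharp.*

Now let $q_0$ have one double zero and otherwise simple zeros. Nearby regular differentials have a short saddle connection $\gamma_e$. If we keep only $\beta=\pm\gamma_e$ in (1.2), with the rays of $q$, the right side becomes explicit. It defines a metric on the bundle of tori $\operatorname{Hom}(\Lambda/\text{torsion},U(1))$. This extends over the discriminant to the *generalized Ooguri–Vafa space* $(\mathcal M^{\rm ov},g_R^{\rm ov})$ of [GMN1, §4.7] and [FZ]. We construct the extension in §5.1.

**Theorem C.** *There are neighbourhoods $U''\Subset U'\Subset U$ of $q_0$ and $c>0$ such that, for all large $R$, there is a local diffeomorphism $\Psi_R:\mathcal M_{U'}\to\mathcal M^{\rm ov}_U$ with*
$$\|g_R-\Psi_R^*g_R^{\rm ov}\|_{C^k(\mathcal M_{U'},\,g_R)}=O(e^{-cR})\qquad\text{for every }k.$$
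*The same estimate holds for the three Kähler forms. The map $\Psi_R$ moves $q$ by $O(e^{-cR})$ and is a finite covering over $\mathcal M^{\rm ov}_{U''}$.*

Nothing is claimed here for small $R$, higher rank, or deeper strata of the discriminant.

**Sources of ideas.** The overall plan is that of [GMN2]. The coordinates in §2 are a version of Bonahon's shear–bend coordinates [B], and their construction from stable lines follows Fenyes [Fe]. Related wall-crossing formulas are due to Allegretti [Al] for punctured surfaces, and to Haiden [Ha] as formal identities for closed ones. Section 5.2 adapts Tulli's Riemann–Hilbert argument. The use of Savin's theorem is borrowed from Y. Li [L].

## 2. Coordinates and wall-crossing on a closed surface

Let $q_*$ have zeros of order at most two. Let $\Sigma^\circ$ be the spectral cover of the complement of its zeros, with the flat metric $|q_*|$. A straight path has *phase* $\vartheta$ if $\sqrt{q_*}=e^{i\vartheta}$ on its unit tangent. A *ray* is a half-infinite straight path, which may start at a zero. A phase is *free* if no saddle connection has that phase.

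Fix a phase. A point is a *forward cut of level $n$* if its forward trajectory hits a zero at time $n$. Backward cuts are defined likewise, and all other points are *regular*. For a free phase, no point is a cut of both kinds.

Paths are polygons whose sides are transverse to the foliation or lie in regular leaves. A path has $O(N)$ cuts of level at most $N$. It is *$N$-simple* if these cuts are all of one kind.

### 2.1. Abelianization

Let $I$ be a closed interval of phases of length less than $\pi$. Call a flat $SL_2(\mathbb C)$ connection *hyperbolic* for $I$ if there are $M,\mu>0$ such that, for all phases in $I$:

* every ray carries a line of flat sections with $|s(t)|\le Me^{-\mu t}|s(0)|$;
* at each regular $x$, the line $L_x$ of the forward ray and the line $L'_x=L_{\sigma x}$ make an angle at least $1/M$.

In holomorphic families we require locally uniform constants and holomorphically varying lines. Everything constructed below is then holomorphic. Implied constants in this section are independent of $N$ and of the phase.

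We compare fibres by parallel transport and write $(ss')=s\wedge s'$. Wedge products of flat sections are constant, so:

> **(F)** If two rays stay a bounded distance apart in the universal cover for time $N$, their lines differ by $O(e^{-\mu N})$.

Thus, along an $N$-simple path, one of $L,L'$ is constant up to $O(e^{-\mu N})$. Let $\Pi_x$ be the projection onto $L_x$ along $L_x'$.

**Proposition 2.1.** *For free $\vartheta\in I$, the lines $L_x$ are the fibres of a rank one local system on $\Sigma^\circ$. Its transport along an $N$-simple path from $x$ to $y$ is*
$$T=\big(1+O(Ne^{-\mu N})\big)\,\Pi_y|_{L_x}.\tag{2.1}$$
*The wedge pairing between $L$ and $\sigma^*L$ is flat.*

*Proof.* Let $x,y,z$ be regular points of an $N$-simple path, with $N$ large. Then $\Pi_y|_{L_x}$ is bounded above and below, and
$$\Pi_z\Pi_y=(1+O(e^{-\mu N}))\Pi_z\quad\text{on }L_x .$$
Indeed, there is no error when $L$ or $L'$ is constant.

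Divide a given path into $O(N)$ arcs that are $N$-simple, and compose the projections. Passing to a common refinement shows that the results for $N$ and $N+1$ differ by a factor $1+O(Ne^{-\mu N})$. So they converge to a multiplicative transport satisfying (2.1).

In a flow box, $\Pi$ depends only on the transverse coordinate. A loop in the box projects to a path on a transversal that cancels by backtracking. Hence its transport is $1+O(Ne^{-\mu N})$ for all $N$, and so equals $1$. Finally, each step preserves the pairing up to $O(e^{-\mu N})$. ∎

At a zero $P$, let $L_0,L_1,\dots$ be the lines of the prongs, in counterclockwise order. As $x\to P$ between prongs $j$ and $j+1$, the pair $\{L_x,L_x'\}$ tends to $\{L_j,L_{j+1}\}$. So consecutive lines are distinct. Close to $P$, the only cuts of level at most $N$ lie on the initial parts of the prongs. By (2.1), transport across prong $j$ therefore tends to the identity of $L_j$ on one sheet. On the other sheet it tends to the projection $L_{j-1}\to L_{j+1}$ along $L_j$.

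If $P$ is simple, there are $s_j\in L_j$ with $(s_0s_1)=(s_1s_2)=(s_2s_0)=1$, unique up to a common sign. Their sum is zero. So the squares $s_j^2$ are the limits of a single flat section $\kappa_P$ of $L^{\otimes2}$ near $P$, and $\kappa_P\cdot\sigma^*\kappa_P=1$. For arbitrary nonzero $s_j\in L_j$,
$$\kappa_P=\frac{(s_1s_2)}{(s_0s_1)(s_2s_0)}\,s_0^2.\tag{2.2}$$

Suppose all zeros are simple. For a path $\gamma$ from $P$ to $P'$, define $Y^\vartheta_\gamma$ by $T_\gamma\kappa_P=Y_\gamma^\vartheta\,\kappa_{P'}$. This gives a character of $\Lambda$, and
$$Y^\vartheta_\gamma=\pm\operatorname{Hol}_L(\hat\gamma).\tag{2.3}$$

### 2.2. The symplectic form

**Proposition 2.2.** *If all zeros are simple, then $\Omega_G=\Omega(Y^\vartheta)$ on any holomorphic family of hyperbolic connections.*

*Proof.* Suppose a graph cuts a closed oriented surface into discs, with a flat frame chosen on each. At a vertex, let $g_1,\dots,g_n$ express the adjacent frames, in cyclic order, in terms of one of them. The cup product formula on the dual complex expresses $\Omega_G$ as a universal multiple of
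$$\sum_{\rm vertices}\ \sum_{j\in\mathbb Z/n}\operatorname{tr}\big(dg_j\,g_j^{-1}\wedge dg_{j+1}\,g_{j+1}^{-1}\big).\tag{2.4}$$
The same formula for $L$ on $\Sigma$ gives the intersection form of $d\log\operatorname{Hol}_L$. By (2.3), this is $\Omega(Y^\vartheta)$.

Fix a fine geodesic triangulation of $C$ with transverse edges, whose vertices are the zeros and some regular points. Add every prong up to length $N$, prolonged to the next edge. The resulting graph has $O(N)$ vertices, and no face contains a cut of level at most $N$.

On each face choose a frame in $L_x\oplus L_x'$ at one regular point. On faces touching a zero, use instead the normalized frames $(s_j,s_{j+1})$. The frames can be taken holomorphic in the parameters and bounded, with bounded inverses, uniformly in $N$.

At a zero, all transition matrices are constant, both for $E$ and for $L$, so they contribute nothing. At most one prong passes through any other vertex. There the $g_j$ are simultaneously triangular up to $O(e^{-\mu N})$. By (2.1), their diagonal entries are the transition functions of $L$ on the two sheets, up to $O(Ne^{-\mu N})$. Cauchy's estimate gives the same bounds for derivatives. For triangular matrices, (2.4) involves only the diagonal entries. The two forms therefore differ by $O(N^2e^{-\mu N})$ for every $N$. ∎

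Now suppose there is one double zero, with lines $L_0,\dots,L_3$. Call "$+$" the sheet on which prong $0$ is outgoing. Fix a path from a simple zero $P_0$ that arrives along prong $0$ on this sheet. Transporting $\kappa_{P_0}$ along it gives $ks_0^2$ for some $k\neq0$. Define
$$\mathsf A=k\,\frac{(s_0s_1)(s_2s_0)}{(s_1s_2)},\qquad \mathsf B=\frac{(s_1s_3)}{k\,(s_0s_1)(s_3s_0)}.\tag{2.5}$$
By the Plücker relation,
$$1-\mathsf{AB}=\frac{(s_0s_1)(s_2s_3)}{(s_1s_2)(s_3s_0)} .$$
This is the holonomy of $L$ around the counterclockwise circle $\hat\gamma_e$ on the $+$ sheet.

Split the double zero into two branch points, and let $\gamma_m$ be the chosen path, ending at one of them. Then $\langle\gamma_e,\gamma_m\rangle=1$. Choose a basis $\gamma'_i$, modulo torsion, of the orthogonal complement of $\gamma_e,\gamma_m$ in $\Lambda$. The classes $\hat\gamma_i'$ have representatives that avoid a disc about the double zero. Let $y_i$ be their holonomies.

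**Lemma 2.3.** *Where $\mathsf A\ne0$, the form $\Omega_G$ is the pullback of*
$$\Omega_{\mathcal T}=\frac{d\mathsf A\wedge d\mathsf B}{1-\mathsf{AB}}+\Omega(y)\qquad\text{on }\ \mathcal T=\{(\mathsf A,\mathsf B,y):\mathsf{AB}\ne1,\ y_i\neq0\}.$$

*Proof.* Here $L_0\ne L_2$. In the previous proof, slit the graph open for a short distance along prongs $0$ and $2$, and give the new face the lines $L_0,L_2$. The double zero becomes two branch points, with triples $(L_0,L_1,L_2)$ and $(L_2,L_3,L_0)$. Subdivide so that no face touches both. The projection rule extends $L$ to the smoothed cover, and the transitions at the other new vertices are triangular. So the same proof applies. By (2.2), $Y_{\gamma_m}=\mathsf A$. Finally, $d\log(1-\mathsf{AB})\wedge d\log\mathsf A$ is the first term of $\Omega_{\mathcal T}$. ∎

### 2.3. Wall-crossing

Let $q_*$ be generic. The next lemma is close to results of Masur–Zorich [MZ].

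**Lemma 2.4.** *Let $G\subset C$ be the union of the saddle connections of one phase. Each component of $G$ is a segment, a loop, or a bigon with both angles $\pi$ on one side. The loops and bigons are exactly the boundary components of the cylinders.*

*Proof.* By genericity, the classes of the edges span a space of rank at most one, so they pair to zero. Their pairing is the signed count of the corners of angle $\pi$ between them. Hence two non-loop edges with a common vertex share both vertices, with opposite cyclic orders. This leaves six possible components.

| Component | Edges | Angles$/\pi$ of its boundary circles | Edges minus weight |
|---|---|---|---|
| segment | 1 | (3,3) | 1/2 |
| loop | 1 | (1), (2) | 1/2 |
| bigon | 2 | (1,1), (2,2) | 1/2 |
| segment with one loop | 2 | (1), (1,1,3) | 1 |
| segment with two loops | 3 | (1), (1), (1,1,1,1) | 3/2 |
| theta graph | 3 | (1,1), (1,1), (1,1) | 3/2 |

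Here a circle has weight $1/2$ if all its angles are odd, weight $1$ if it is $(2,2)$, and weight $0$ if it is $(2)$.

Linear relations among the edge classes come from those components of $C\setminus G$ on which $\sqrt{q_*}$ is single-valued. Such a component has no boundary circle $(2)$. Also, $\sqrt{q_*}$ integrates to zero over its boundary, but not over a circle whose angles are all odd. So its boundary has weight at least $1$.

Consequently the last column, summed over the components of $G$, is at most $1$. This excludes the last two rows. In the fourth row the component would be all of $G$, and the cylinder bounded by the circle $(1)$ would have no second boundary. ∎

**Proposition 2.5.** *Consider a connection hyperbolic for $I$, and a loop $p$ in $\Sigma^\circ$. As a function of the free phase, $\operatorname{Hol}^\vartheta_L(p)$ has one-sided limits at each interior $\vartheta_0\in I$, and*
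$$\frac{\operatorname{Hol}^{\vartheta_0+}_L(p)}{\operatorname{Hol}^{\vartheta_0-}_L(p)}=\exp\sum_{\arg Z_\beta=\vartheta_0}(p\cdot\hat\beta)\,F_\beta(Y_\beta^{\vartheta_0+}).\tag{2.6}$$
*If the product of these jumps converges absolutely, then the ratio of the holonomies at two free phases is the product of the jumps between them.*

*Proof.* Choose $p$ transverse to all phases in $I$, with no corner on a saddle connection.

*Step 1: the change comes only from jumps.* Let $\Theta_N\subset I$ consist of the phases of segments of length at most $3N$ between zeros or corners, together with a $1/N$-net. By Masur's quadratic bound for saddle connections [Ma], with the corners as marked points, $|\Theta_N|=O(N^2)$.

Take two free phases in one component of $I\setminus\Theta_N$. As the phase varies, a cut moves along a side of $p$, and its level changes by at most the length $d$ of $p$. It can disappear, or collide with another cut, only at the phase of a segment between zeros or corners. So for large $N$, the cuts of level at most $N+d$ at the first phase persist and stay distinct. At every intermediate phase they include all cuts of level at most $N$.

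Choose continuously moving sample points between these cuts. By (F), their lines change by $O(e^{-\mu N})$. By (2.1), the two holonomies have ratio $1+O(N^2e^{-\mu N})$. This gives the one-sided limits. It also shows that the total ratio is the product of the jumps at $\Theta_N$, up to $1+O(N^4e^{-\mu N})$.

*Step 2: each jump is a product of cross-ratios.* Let $s$ be a lifted saddle connection of phase $\vartheta_0$. At that phase, let $u^\pm$ and $v^\pm$ be the limits of $L$ and $L'$ from the left $(+)$ and right $(-)$ of $s$. Put
$$Q(s)=\frac{(u^+v^-)(u^-v^+)}{(u^+v^+)(u^-v^-)} .$$
Both lifts of a saddle connection have the same $Q$.

Surround each $\vartheta_0$-cut of level at most $N+1$ on $p$ by a tiny arc, and let $\vartheta$ be close to $\vartheta_0$. The complementary arcs are $N$-simple. So are the tiny arcs whose cut does not lie on a saddle connection. By (2.1), these arcs contribute equally on both sides of $\vartheta_0$, up to a total error $O(N^2e^{-\mu N})$.

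Suppose an arc crosses $s$ from right to left, so that its intersection number with $s$ is $-1$. For $\vartheta>\vartheta_0$, forward rays from its left half stay just left of the continuation of $s$ for time $N$. Backward rays from its right half stay just right of it. So both halves are $N$-simple. Up to $O(e^{-\mu N})$, the pair $(L,L')$ takes the successive values
$$(u^-,v^-),\quad(u^+,v^-),\quad(u^+,v^+).$$
The transport $u^-\to u^+$ is thus the projection along $v^-$. For $\vartheta<\vartheta_0$ it is the projection along $v^+$. The ratio of the two is $Q(s)^{-1}$. Letting $N\to\infty$, the jump is $\prod_sQ(s)^{p\cdot\hat s}$, taken over the saddle connections in $C$.

*Step 3: the cross-ratios.* Use an affine coordinate on $\mathbb P^1$ with $u^+=\infty$. By (2.2), a triple $(\infty,w,w')$ has $\kappa=(w'-w)(u^+)^2$. As $\vartheta\downarrow\vartheta_0$, the levels of the forward cuts inside $s$ tend to infinity. So the transport along $s$ tends to the identity of $u^+$.

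If $s$ is a segment component, the triples at its initial and final points tend to $(u^+,v^+,v^-)$ and $(u^+,v^-,u^-)$. Hence
$$Y_s=\frac{v^--v^+}{u^--v^-},\qquad Q(s)=\frac{u^--v^+}{u^--v^-}=1+Y_s .$$

Otherwise, choose the lift with the cylinder on its left, and unroll it to a chain $s_j=[P_{j-1},P_j]$. Let $w_j$ be the line of the third prong at $P_j$. The lines $u^+,v^+$ are common to the chain. For $s_j$ we have $u^-=w_j$ and $v^-=w_{j-1}$. The triple at $P_j$ tends to $(u^+,w_{j-1},w_j)$, so
$$Y_{s_j}=\frac{w_{j-1}-w_{j-2}}{w_j-w_{j-1}} .$$
The line $w_i$ is a limit of lines of backward rays that follow the chain as far as $P_i$. By (F), $w_i\to v^+$ as $i\to-\infty$. Therefore
$$Q(s_j)=\frac{w_j-v^+}{w_j-w_{j-1}}=1+Y_{s_j}+Y_{s_j}Y_{s_{j-1}}+\cdots .$$
Let $\beta$ be the core of the cylinder. The sum is $(1-Y_\beta)^{-1}$ for a loop and $(1+Y_{s_j})(1-Y_\beta)^{-1}$ for a bigon. Each cylinder has two boundary components, and (2.6) follows. ∎

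## 3. Estimates along twistor lines

Let $q_*$ lie in $\mathcal K$ or equal $q_0$. Choose $\rho$ so that the flat discs of radius $2\rho$ about its zeros are embedded and disjoint. Let $\delta\le\rho/100$, and let $\Sigma_\delta\subset\Sigma^\circ$ be the complement of the $\delta$-discs. Take $q$ so close to $q_*$ that $\lambda=\sqrt q$ satisfies $|\lambda/\sqrt{q_*}-1|<1/20$ on $\Sigma_\delta$. Unless stated otherwise, constants are now independent of $R$, $\zeta$ and the Higgs bundle.

On $\Sigma_\delta$ write $E=E_+\oplus E_-$ and $H=\varphi/\lambda$. We use the following estimates of Mochizuki [Mo1, §2]. For large $R$,
$$|\varphi|=O(1)\ \text{ on }C,\qquad R\,|H-H^\dagger|+|DH|\le\epsilon:=e^{-cR}\ \text{ on }\Sigma_\delta.\tag{3.1}$$
Here $c>0$ depends on $\delta$, and we may decrease it when needed.

Let $D^d$ be the diagonal part of $D$. The difference $D-D^d$ has type $(1,0)$, and the curvature $-R^2[\varphi,\varphi^\dagger]$ of $D$ is off-diagonal. Hence $D^d$ is flat, and so is
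$$\nabla^d_\zeta=D^d+\lambda_\zeta H,\qquad\lambda_\zeta=R(\zeta^{-1}\lambda+\zeta\bar\lambda).$$
For $|\zeta|\le1$, the difference $b=\nabla_\zeta-\nabla_\zeta^d$ is $O(\epsilon)$, and its diagonal part is $O(\epsilon|\zeta|)$.

The quaternionic structure $j$ of $E$ carries $\nabla_\zeta$ to $\nabla_{\zeta^*}$, where $\zeta^*=-1/\bar\zeta$. It conjugates wedge products. On paths of bounded length, it carries $\nabla_\zeta^d$-flat sections of $E_\pm$ to $\nabla^d_{\zeta^*}$-flat sections of $E_\mp$, with relative error $O(\epsilon)$. So it suffices to prove the next two results for $|\zeta|\le1$.

Call a unit speed path in $\Sigma_\delta$ *monotone* if $\operatorname{Re}(e^{-i\arg\zeta}\lambda)\ge1/10$ on its tangent.

**Lemma 3.1.** *For large $R$, every half-infinite monotone path carries a unique line of exponentially decaying flat sections. On a subpath of bounded length, such a section equals $\psi+O(\epsilon)|\psi|$ for a $\nabla^d_\zeta$-flat section $\psi$ of $E_+$. The line persists, with uniform decay and holomorphic dependence, for connections $C^0$-close to $\nabla_\zeta$.*

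*Proof.* Differentiating with $D^d$, the components $s_\pm$ of a flat section and its slope $u=s_-/s_+$ satisfy
$$s_+'=-(\lambda_\zeta+b_{11}+b_{12}u)s_+,\qquad u'=(2\lambda_\zeta+b_{11}-b_{22})u-b_{21}+b_{12}u^2.\tag{3.2}$$
Here $\operatorname{Re}\lambda_\zeta\ge R/(10|\zeta|)$, and $D^d$ is unitary up to $O(\epsilon)$. So the backward flow preserves the disc $|u|\le\epsilon|\zeta|$ and contracts it at rate at least $1$. The nested images of this disc determine the line. The first equation gives the decay and the approximation. The same argument applies to nearby connections, with uniform convergence, which gives holomorphy. ∎

**Proposition 3.2.** *The connection $\nabla_\zeta$, and all nearby flat connections, are hyperbolic for $|\vartheta-\arg\zeta|\le\pi/3$. Let $\vartheta$ be free. Let $p$ be a path outside the $\rho$-discs, with bounded length and a bounded number of sides. On $E_+$-components, $T_p$ is the $\nabla^d_\zeta$-transport times $1+O(\epsilon\min(1,|\zeta|))$.*

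*Proof.* Suppose a ray crosses a $\rho$-disc within $2\delta$ of the centre. Replace the chord by two segments meeting at distance $2\delta$ from the centre, on the same side. The direction changes by less than $\pi/20$, so the new path is monotone. Lemma 3.1 now gives both hyperbolicity conditions at points outside the discs. They follow at other points by transport over a bounded distance.

Along $p$, the slopes $u$ of $L$ over $E_+$ and $v$ of $L'$ over $E_-$ are at most $\epsilon|\zeta|$. Compute $T_p$ using one-sided limits at the cuts of level at most $N$, and let $N\to\infty$. Between cuts, (3.2) gives a total error $O(\epsilon|\zeta|)$. Backward cuts contribute nothing. A forward cut of level $n$ multiplies $s_+$ by $(1-u^-v)/(1-u^+v)$. Contraction along the common part of the two rays gives $|u^+-u^-|=O(\epsilon|\zeta|e^{-n})$. There are $O(1+n)$ cuts of level at most $n$, so these errors are summable. ∎

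Suppose now that $q_*$ has simple zeros. Near a zero of $q$, write $\varphi=\left(\begin{smallmatrix}0&1\\z&0\end{smallmatrix}\right)dz$ and $z=w^2$. In the frame $(1,w)$ of $E_+$, the connection form of $D^d$ is $dw/2w+O(1)\,dw$. By flatness, $D^d$ is a logarithmic connection with residues $1/2$. Hence there is a unique holomorphic form $\alpha$ on $\Sigma$ such that $D^d-\alpha$ has unitary holonomy on $E_+$. The real periods of $\alpha$ are $O(\epsilon)$ by (3.1), so all its periods are.

On the Hitchin section $E_+^2=\mathcal O(-\mathcal P)$, and the unitary holonomy is $\pm1$. In general, the unitary holonomy along $\hat\gamma$ is therefore $\pm e^{i\theta_\gamma}$.

**Proposition 3.3.** *For free $\vartheta$ and $|\arg\zeta-\vartheta|<\pi/3$, we have $Y^\vartheta_\gamma(\nabla_\zeta)=Y^{\rm sf}_\gamma e^{f^\vartheta_\gamma(\zeta)}$. Here $f^\vartheta_\gamma=O(\epsilon\|\gamma\|)$ is additive in $\gamma$ and holomorphic in $\zeta$, with limits*
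$$f^\vartheta_\gamma(0)=-\int_{\hat\gamma}\alpha,\qquad f_\gamma^\vartheta(\infty)=\overline{\int_{\hat\gamma}\alpha}.\tag{3.3}$$
*On the Hitchin section these limits vanish.*

*Proof.* By (2.3) and Proposition 3.2, the formula and the first limit hold up to a sign. This sign is constant, since the Hitchin fibre and the sector are connected.

On the Hitchin section with $|\zeta|=1$, the connection is Fuchsian [Hi]. The line of a ray is then the image of its endpoint under the boundary homeomorphism to $\mathbb{RP}^1$. The triples at all zeros are real and have the same cyclic orientation. So (2.2) gives $Y^\vartheta_\gamma>0$, and the sign is $+$.

Applying $j$ gives $f_\gamma^{\vartheta+\pi}(\zeta^*)=-\overline{f^\vartheta_\gamma(\zeta)}$, and hence the second limit. On the Hitchin section, $f$ is real on the unit circle. Then $f(\infty)=\overline{f(0)}$, and both limits vanish. ∎

## 4. Proofs of Theorem A and Corollary B

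We have $\|\beta\|=O(l_\beta)$, by integrating closed forms supported away from $\mathcal P$. The number of $\beta$ with $l_\beta\le n$ is at most $e^{O(n)}$, uniformly on $\mathcal K$, because geodesics in the universal cover are unique. For small $\eta$ it follows that
$$|Y^{\rm sf}_\beta(\zeta)|\le\exp\big(-c'Rl_\beta(|\zeta|+|\zeta|^{-1})\big)\tag{4.1}$$
within angle $\pi/3$ of $\ell_\beta$. For large $R$, all sums over $\mathcal S$ below therefore converge absolutely.

**Solving the equation.** Parametrize each ray by $s=\log|\zeta|$. The unknowns are the functions $g_\beta=\log(Y_\beta/Y^{\rm sf}_\beta)$ on $\ell_\beta$, with norm
$$\|g\|=\sup_\beta\ l_\beta^{-1}\big(\|g_\beta\|_\infty+\|g_\beta'\|_2\big).$$
Terms with coinciding rays have coefficient zero, by genericity. The other terms are convolutions with $\coth\frac{s+i\tau}2$, where $0<\tau<2\pi$.

Subtract the bounded kernel $\tanh\frac s2$, whose derivative is integrable. The Fourier transform of the remainder is a constant multiple of $(e^{(\pi-\tau)k}-1)/\sinh\pi k$, which is bounded uniformly in $\tau$. So these convolutions are uniformly bounded from $L^1\cap H^1$ to $\{g\in L^\infty,\ g'\in L^2\}$.

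By (4.1), the right side of (1.2) is a holomorphic map from the ball $\|g\|<2$ into a ball of exponentially small radius. By Cauchy's estimate it contracts the unit ball. The same holds when $Z,\bar Z,\theta$ vary as independent complex parameters in a small neighbourhood. This proves part 1. It also gives uniqueness in the unit ball, and exponential smallness of all parameter derivatives of $g$.

**The geometric coordinates solve it.** For $\beta$ of phase $\vartheta_\beta$, put $Y_\beta(\zeta)=Y_\beta^{\vartheta_\beta+}(\nabla_\zeta)$. Propositions 2.5 and 3.3 give, on the common sector,
$$f_\gamma^{\vartheta'}-f_\gamma^\vartheta=\sum_{\vartheta<\vartheta_\beta<\vartheta'}\langle\gamma,\beta\rangle F_\beta(Y_\beta).$$
There is no ambiguity by $\pi i$, since both sides are small on generators of $\Lambda$.

Form the integrals $I_\beta$ from these functions. Let $I_\beta^\vartheta$ be the analytic continuation of $I_\beta$ from the ray of phase $\vartheta$ to the sector $|\arg\zeta-\vartheta|<\pi/6$. Rotating the contour and using (4.1) bounds it by $O(e^{-c'Rl_\beta})$. By the residue theorem, $I^{\vartheta'}_\beta-I_\beta^\vartheta$ equals $F_\beta(Y_\beta)$ if $\vartheta<\vartheta_\beta<\vartheta'$, and vanishes otherwise.

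Hence the functions $f^\vartheta_\gamma-\sum_\beta\langle\gamma,\beta\rangle I^\vartheta_\beta$ glue to a bounded holomorphic function on $\mathbb C^*$, which is constant. Put $r_\gamma=\sum_\beta\langle\gamma,\beta\rangle I_\beta(0)$. Since $I_\beta(\infty)=-I_\beta(0)$, the limits (3.3) show that the constant is $-i\operatorname{Im}\int_{\hat\gamma}\alpha$, and that $r_\gamma=-\operatorname{Re}\int_{\hat\gamma}\alpha$.

Define $\Phi_R$ to be the fibrewise translation
$$\theta_\gamma\longmapsto\theta_\gamma-\operatorname{Im}\int_{\hat\gamma}\alpha .\tag{4.2}$$
We have shown that the geometric coordinates of $\mathbf x\in\mathcal M_U$ solve (1.2) with parameters $\Phi_R(\mathbf x)$. By Cauchy's estimate, the $F_\beta(Y_\beta)$ are exponentially small in $L^1\cap H^1$. The equation then places this solution in the unit ball. By uniqueness,
$$Y^{\arg\zeta}(\nabla_\zeta(\mathbf x))=Y(\Phi_R(\mathbf x),\zeta).$$
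A phase not containing any $\ell_\beta$ is free, by Lemma 2.4. So Proposition 2.2 gives $\varpi_R=\Phi_R^*\Omega(Y)$.

Let $J_q$ be the linear map taking the real periods of an odd holomorphic form to its imaginary periods. Then $\theta\mapsto\theta-J_q\operatorname{Re}r(q,\theta)$ is a left inverse of $\Phi_R$. It is exponentially close to the identity in every $C^k$, so it is a diffeomorphism. Hence so is $\Phi_R$. This proves Theorem A. ∎

**Proof of Corollary B.** Enlarge $\mathcal K$ slightly, and first let $q=q_*$ be generic. Let $Z$ and $\bar Z$ vary independently by $1/R$, and let $|\operatorname{Im}\theta|\le1$. On $\ell_\beta$,
$$|Y_\beta^{\rm sf}|\le\exp\big(-(4R-O(1))\,l_\beta\cosh s\big).$$
So the iteration map and its Lipschitz constant are $O(Re^{-4Rl})$. By Cauchy's estimate, $\log(Y/Y^{\rm sf})$ and $r$ are $O(R^ke^{-4Rl})$ together with their first derivatives. This proves the first assertion.

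Up to $O(R^ke^{-8Rl})$, we may keep only the first iterate, the linear term of $F_\beta$, and the classes with $l_\beta<2l$. A cylinder this short is bounded by two loops, which accounts for its coefficient $2$. To this accuracy,
$$\Omega(Y)-\Omega(Y^{\rm sf})=\sum_{\pm s}dI_s\wedge d\log Y_s^{\rm sf},$$
where $I_s$ has $Y_s^{\rm sf}$ in place of $F_s(Y_s)$.

The Hitchin section is fixed by $\Phi_R$, and $\theta=0$ there. On it, each summand equals
$$-\frac{R^2}{4\pi i}\int_{\ell_s}\frac{d\zeta'}{\zeta'}\frac{(\zeta+\zeta')^2}{\zeta\zeta'}\,Y_s^{\rm sf}(\zeta')\ dZ_s\wedge d\bar Z_s .$$
Its $\zeta^0$ coefficient is $\frac{iR^2}\pi K_0(4Rl_s)\,dZ_s\wedge d\bar Z_s$. The $\zeta^0$ coefficient of $\Omega(Y^{\rm sf})$ is $-2iR^2\sum\operatorname{Im}\tau_{ij}\,dZ_{\gamma_i}\wedge d\bar Z_{\gamma_j}$. Comparing the two gives the formula.

The constants are uniform, so the general case follows by continuity. Indeed, saddle connections persist under perturbation, and a limit of saddle connections can break only if its length is at least $2l$. ∎

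## 5. Proof of Theorem C

Take $q_*=q_0$. Rotating $\varphi$ and $\zeta$ together, we may assume that the phase $0$ is free. Write $\zeta=e^t$.

Near the double zero there is a coordinate $z$, holomorphic in $q$, in which $q=(z^2+2m)\,dz^2$ [HM]. On the $+$ sheet, $\lambda$ has the primitive
$$w=\tfrac12z^2+m\log z+O(m^2z^{-2}).$$
Let $z_0$ be the point where prong $0$ leaves the $\rho$-disc. Then
$$Z_{\gamma_e}=2\pi im,\qquad Z_{\gamma_m}=h_1+W,\qquad W=2w(i\sqrt{2m})=m\big(\log\tfrac m2-1+i\pi\big),$$
where $h_1=2\int_{P_0}^{z_0}\lambda-2w(z_0)$ is holomorphic in $q$.

The functions $m$ and $b_i=\operatorname{Re}Z_{\gamma_i'}$ are coordinates near $q_0$. Indeed, if $dm(\dot q)=0$, then $\dot q/\lambda$ is an odd holomorphic form on the normalized spectral curve, and such a form is determined by its real periods. Let $U$ be a small product of balls in these coordinates.

Every Higgs bundle over $U$ is stable, since $q$ has a simple zero. The manifold $\mathcal M_U$ is connected, because its regular part is connected and dense. For small $t$, Proposition 3.2 and (2.5) at phase $0$ define a map
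$$\chi_t=(\mathsf A,\mathsf B,y)(\nabla_{e^t}):\mathcal M_U\to\mathcal T .$$

### 5.1. The model

For $(u,v)\in\mathbb C^2$, put $a=uv$ and $\nu=|u|^2-|v|^2$, and assume $|\nu|<1$. Set
$$\xi=\nu-a/\zeta+\bar a\zeta,\qquad r_n=\sqrt{(\nu+n)^2+4|a|^2},\qquad p_n=\tfrac12(r_n+|\nu+n|).$$
Define
$$A^o(t)=\sqrt{2\pi}\,(u+\bar v\zeta)\,e^{(\xi-\frac12)t}\prod_{n\ge1}\frac{\sqrt{p_np_{-n}}}{n}\Big(1+\frac{\bar a\zeta}{p_n}\Big)\Big(1+\frac a{p_{-n}\zeta}\Big)e^{-(a/\zeta+\bar a\zeta)/n},$$
and $B^o(t)=\overline{A^o(-\bar t-i\pi)}$. Compare the twistorial Gamma function of [CNV]. These functions are smooth in $(u,v)$ and entire in $t$.

We have $\xi=(u+\bar v\zeta)(\bar u-v/\zeta)$. For $n\geq1$ we also have
$$n\pm\xi=p_{\pm n}\Big(1\mp\frac{a}{p_{\pm n}\zeta}\Big)\Big(1\pm\frac{\bar a\zeta}{p_{\pm n}}\Big).$$
The product formula for the sine gives the first of the identities
$$A^oB^o=1-e^{2\pi i\xi},\qquad A^o(t+2\pi i)=-e^{2\pi i\xi}A^o(t),\tag{5.1}$$
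and the second is immediate.

Let $a\ne0$. Then $A^o$ has no zeros in the strip $|\operatorname{Im}t-\arg a|<\pi$. Since $p_{\pm n}=n\pm\nu+O(1/n)$, we can compare the product with $1/\Gamma(1-\nu+a/\zeta)$ as $\zeta\to0$, and with $1/\Gamma(1+\nu+\bar a\zeta)$ as $\zeta\to\infty$. On closed substrips, Stirling's formula gives
$$|A^o|\asymp|\mathcal E(W^o/R)|,\qquad W^o=a(\log a-1+\gamma_{\rm Euler}).\tag{5.2}$$

Now impose $a=Rm$. The function $h=Z_{\gamma_m}-W^o/R$ has the form $h_0(q)-m\log R$, with $h_0$ holomorphic on $U$ and independent of $R$. Put
$$\mathsf A^o=\mathcal E(h)A^o,\qquad\mathsf B^o=\mathcal E(-h)B^o,\qquad y_i^o=e^{i\theta_i}\mathcal E(Z_{\gamma_i'}),\qquad\chi_t^o=(\mathsf A^o,\mathsf B^o,y^o).$$

This is the Ooguri–Vafa model. To see this, set $Y_{\gamma_e}=-e^{2\pi i\xi}$. Consider the function equal to $\mathsf A^o$ for $|\operatorname{Im}t-\arg m|<\pi/2$, and to $1/\mathsf B^o$ on the next half-turn. By (5.1) and (5.2), it has the same jumps and growth as the function $Y_{\gamma_m}$ given by (1.2) with $\beta=\pm\gamma_e$. Their quotient is therefore constant. By the symmetry $\zeta\mapsto\zeta^*$ it has modulus one, and it is absorbed into $\theta_{\gamma_m}$.

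In particular, for $0<\nu<1$, the functions $A^o$ with parameters $(a,\nu)$ and $(a,\nu-1)$ agree up to a phase. By continuity this also holds at $a=0$. Identifying points with the same function $A^o$ gives a smooth four-manifold $O$, which is the Ooguri–Vafa manifold. Then $\mathcal M_U^{\rm ov}$ is the set of triples $(q,o,(\theta_i))$ with $o\in O$ and $a(o)=Rm(q)$.

We use the following charts.

* On $\mathcal M^{\rm ov}_U$, use $(Rb_i,\theta_i)$ and a chart of $O$. For $|a|\le2$, take this chart from a fixed finite atlas. For $|a|>2$, use $(a,\nu,\theta_{\gamma_m})$.
* On $\mathcal T$, use $\log y_i$ and two more functions. For $|a|\le2$, these are $\mathsf A/k_0$ and $k_0\mathsf B$, where $k_0$ is the value of $e^{-2R\operatorname{Re}h}$ at the centre of the chart. For $|a|>2$, they are $\log(1-\mathsf{AB})$ and either $\log\mathsf A$ (if $\operatorname{Re}a\ge0$) or $\log\mathsf B$ (if $\operatorname{Re}a<0$).

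Call a quantity *tame* if it is bounded by a power of $R$.

**Lemma 5.1.** *For small $U$ and large $R$, the map $\chi_0^o$ is an open embedding. In the charts above, its inverse Jacobian is tame, and so is each derivative of $\chi^o_t$ for $|t|\le1/R$.*

*Proof.* The derivative bounds follow from the product formula for $|a|\le2$. For $|a|>2$ they follow from the integral formula, with contours rotated if necessary.

At $t=0$ we have
$$\log y_i^o=-2Rb_i+i\theta_i,\qquad \log(1-\mathsf A^o\mathsf B^o)=2\pi i\nu+4\pi\operatorname{Im}a .$$
Hold these fixed, with $|\nu|\le\frac12$. Since $p_n|1+a/p_n|^2=r_n+2\operatorname{Re}a$, we get
$$V:=\frac{\partial\log|\mathsf A^o|}{\partial\operatorname{Re}a}=-\frac{\partial\log|\mathsf B^o|}{\partial\operatorname{Re}a}=\frac1{r_0}+\sum_{n\ge1}\Big(\frac1{r_n}+\frac1{r_{-n}}-\frac2n\Big)+2\log R+O(1).$$
The sum is $-2\log(1+|a|)+O(1)$. So $V\ge1+1/r_0$ for small $U$ and large $R$.

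The Jacobian density is comparable to $V\,d^2a\,d\nu\,d\theta_{\gamma_m}\prod d(Rb_i)\,d\theta_i$. Moreover, $r_0^{-1}d^2a\,d\nu\,d\theta_{\gamma_m}$ is a multiple of Lebesgue measure in $(u,v)$. This bounds the Jacobian below, including at $u=v=0$.

Finally, $\mathsf A^o$ and $\mathsf B^o$ vanish together only at $u=v=0$. Since $V>0$, their moduli determine $\operatorname{Re}a$. Whichever is nonzero then determines the remaining angle. So $\chi_0^o$ is injective. ∎

The forms $\varpi^o=(\chi_t^o)^*\Omega_{\mathcal T}$ are holomorphic in $\zeta\in\mathbb C^*$ and satisfy $\varpi^o(\zeta^*)=\overline{\varpi^o(\zeta)}$. By the integral formula and the relation $\sum dZ_{\gamma_i}\wedge dZ_{\gamma^i}=0$, they have at most simple poles at $0$ and $\infty$. So they have the form (1.1). They have at most half rank, and $\varpi^o(1)$ is holomorphic symplectic. Hence they define a pseudo-hyperkähler structure [HKLR, FZ]. Its positivity will also follow from §5.4.

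### 5.2. Local Stokes data

Choose constants in the following order: $r\ll\rho$, then $\delta\ll r^2$, then $U$, then the exponent $c$ in $\epsilon$. Write $f\approx g$ for $f=(1+O(\epsilon))g$, and put $S=R(|\zeta|+|\zeta|^{-1})$.

Fix $\mathbf x\in\mathcal M_U$ and put $a=Rm$. Work on the universal cover of the annulus between the $\delta$-disc and the boundary of the $\rho$-disc. Choose $D^d$-flat sections $e_\pm$ of $E_\pm$ with $|e_+|\approx1$ and $(e_+e_-)=1$. Put $\psi_\pm=\mathcal E(\pm w)e_\pm$. Let $e^{2\pi i\nu}$ be the phase of the monodromy of $e_+$, with $|\nu|\le\frac12$, and define $\xi$ as before. The monodromy of $\psi_\pm$ is $\approx e^{\pm2\pi i\xi}$.

Let $\phi$ be a free phase, lifted to a bounded interval of $\mathbb R$, and let $|\operatorname{Im}t-\phi|\le\pi/3$. For $k\in\mathbb Z$, let $z_k$ be the point where the $k$-th prong leaves the $\rho$-disc. Its argument is close to $(\phi+k\pi)/2$. Let $s_k$ be the flat section decaying along this prong. Normalize it so that at $z_k$ its $E_\pm$-component is $\psi_\pm$, with sign $(-1)^k$. Then
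$$s_k=\psi_\pm+O(\epsilon)|\psi_\pm|\qquad\text{for }r\le|z|\le2r,\quad\big|\arg z-\tfrac{\phi+k\pi}2\big|\le\tfrac\pi2.\tag{5.3}$$
Indeed, by Lemma 3.1 it suffices to join such a point to $z_k$ monotonically. In the coordinate $(-1)^ke^{-i\phi}z^2/2$, move to the right and away from the real axis at angle $\pi/20$, until the real part is $3r^2$. Then go straight to $z_k$.

In particular, $(s_ks_{k+1})\approx(-1)^k$. Define
$$A_\phi=(s_0s_2),\qquad B_\phi=(s_{-1}s_1).$$

**Lemma 5.2.**

(a) $A_\phi B_\phi=1-e^{2\pi i\xi}+O(\epsilon)(1+|e^{2\pi i\xi}|)$.

(b) $A_{\phi+2\pi}(t+2\pi i)\approx-e^{2\pi i\xi}A_\phi(t)$ *and* $B_{\phi+\pi}(-\bar t+i\pi)\approx\overline{A_\phi(t)}$.

(c) $A_\phi=O(e^{C_1rS})$, *with $C_1$ independent of $r$. Where both are defined,* $A_{\phi'}=(1+O(\epsilon))A_\phi+O(e^{-\rho S/30})$.

(d) *If $A_\phi(t)=0$, then* $\operatorname{Re}\big((\zeta^{-1}+\bar\zeta)a\big)\le O(\epsilon)$.

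(e) *If $m\ne0$, then $|A_\phi|\asymp|\mathcal E(W)|$ as $\operatorname{Re}t\to\pm\infty$ with $|\operatorname{Im}t-\arg m|\le2\pi/3$. The constants in (e) may depend on $\mathbf x$ and $R$.*

By (b), statements (c)–(e) have counterparts for $B_\phi$.

*Proof.* Part (a) is the Plücker relation for $s_{-1},s_0,s_1,s_2$, together with $s_{k+4}\approx e^{\pm2\pi i\xi}s_k$. The latter also gives the first half of (b). Applying $j$ gives the second half.

(c) The first bound follows from (5.3), the bound $|\varphi|=O(1)$, and Gronwall's inequality across $|z|\le2r$.

Let $s_k'$ be the sections for $\phi'$. The point with $z^2/2=\rho e^{i\operatorname{Im}t}/20$ is joined to both $z_0$ and $z_0'$ by monotone segments. Evaluating there gives $(s_0s_0')=O(e^{-\rho S/30})$. Also $(s_0's_1)\approx1$ by (5.3). Hence
$$s_0'=(1+O(\epsilon))s_0+O(e^{-\rho S/30})s_1 .$$
The same holds with $s_2,s_2'$ in place of $s_0,s_0'$, and (c) follows.

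(d) Let $s$ be any nonzero flat section, and write $R\varphi=\Phi\,dz$. Direct calculation gives
$$\partial_z|s|^2=-(\zeta^{-1}+\bar\zeta)\langle\Phi s,s\rangle,\qquad\partial_z\partial_{\bar z}|s|^2=(1+|\zeta|^2)|\Phi^\dagger s|^2+(1+|\zeta|^{-2})|\Phi s|^2 .$$
By the Cauchy–Schwarz inequality, $\log|s|$ is subharmonic.

If $A_\phi=0$, then $s_0$ and $s_2$ are proportional. By (5.3), $\log|s_0|=\log|\psi_+|+O(\epsilon)$ all the way around the circles $|z|=r$ and $|z|=2r$. Its mean on the outer circle minus its mean on the inner one is
$$-\log2\cdot\operatorname{Re}\big((\zeta^{-1}+\bar\zeta)a\big)+O(\epsilon).$$
This is nonnegative by subharmonicity.

(e) Choose $\phi'$ with $|\phi'-\arg m|<\pi/2$ and $|\phi'-\operatorname{Im}t|\le\pi/4$. Finitely many choices suffice. The $q$-trajectory of phase $\phi'$ through $z=0$ passes between the two zeros. It leaves $|z|<r$ at arguments close to $\phi'/2$ and $\phi'/2+\pi$. Joining these exit points to $z_0$ and $z_2$ gives a path from $z_2$ to $z_0$ on which $\operatorname{Re}(\lambda/\zeta)>0$.

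On this fixed path, $b$ is bounded as $\zeta\to0$. So the argument of Lemma 3.1 applies for small $\zeta$, with slope $O(|\zeta|)$. It gives
$$|A_\phi|\asymp\Big|\mathcal E\Big(w(z_0)+w(z_2)-\int_{z_2}^{z_0}\lambda\Big)\Big|=|\mathcal E(W)|,$$
where the equality follows by deforming the path through the zero $i\sqrt{2m}$. The same argument gives $|B_{\phi+\pi}|\asymp|\mathcal E(-W)|$ as $\zeta\to0$ in the opposite sector. By (b), this is the claim for $A_\phi$ as $\zeta\to\infty$. ∎

We now relate $A_0,B_0$ to $\chi_t$. Let $p$ run from $\sigma z_0$ to $z_0$ by going out and back along the chosen path, turning around $P_0$. The relation $\kappa_{P_0}\cdot\sigma^*\kappa_{P_0}=1$ says that $k^2(s_0\wedge T_p^{-1}s_0)^2=1$. By Proposition 3.2, $k\approx e^{i\theta_0}\mathcal E(h_1)$ for a real constant $\theta_0$. So, with real constants $\theta_i$,
$$\mathsf A\approx e^{i\theta_0}\mathcal E(h_1)A_0,\quad\mathsf B\approx e^{-i\theta_0}\mathcal E(-h_1)B_0,\quad1-\mathsf{AB}\approx e^{2\pi i\xi},\quad y_i\approx e^{i\theta_i}\mathcal E(Z_{\gamma_i'}).\tag{5.4}$$
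By (d), $\mathsf A$ does not vanish identically. Lemma 2.3 therefore gives $\chi_t^*\Omega_{\mathcal T}=\varpi_R(e^t)$ on all of $\mathcal M_U$. In particular, $\chi_t$ is a local biholomorphism for the complex structure $\zeta=e^t$.

### 5.3. Comparison of twistor lines

**Proposition 5.3.** *Let $U'\Subset U$. For each $\mathbf x\in\mathcal M_{U'}$ there is $\mathbf x^o\in\mathcal M_U^{\rm ov}$ over the same $q$ such that, in the charts of Lemma 5.1,*
$$\chi_t(\mathbf x)-\chi_t^o(\mathbf x^o)=O(\epsilon^{1/4})\qquad\text{for }|t|\le1/R .$$

*Proof.* Give $\mathbf x^o$ the same $q,\nu,\theta_i$ as $\mathbf x$. Only the phase of $\mathsf A^o$ remains to be chosen. Put $d=|a|+|\nu|$.

*Case 1: $a\ne0$ and $d\ge\epsilon^{1/2}$.* The argument in this case works over all of $U$.

Suppose $\zeta$ is at a fixed angular distance from the line $\mathbb Rm$. Then $\operatorname{dist}(\xi,\mathbb Z)$ is at least a constant multiple of $d$. By (a),
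$$A_\phi B_\phi=(1-e^{2\pi i\xi})(1+O(\epsilon^{1/2})).$$
By the first half of (c), $|A_\phi|$ and $|B_\phi|$ are then at least a constant multiple of $\epsilon^{1/2}e^{-C_1rS}$. Since $r\ll\rho$, the second half of (c) becomes a relative estimate. So for such $\zeta$, all of the functions
$$G_\phi=\mathcal E(h_1)A_\phi/\mathsf A^o,\qquad G'_\phi=\mathcal E(h_1)\mathsf B^o/B_\phi$$
agree up to factors $1+O(\epsilon^{1/2})$. By (b) and (5.1), they are $2\pi i$-periodic to the same accuracy.

Next, $A_\phi$ has no zero with $|\operatorname{Im}t-\arg m|\le\pi/3$. At such a zero, (d) would give $|a|(|\zeta|+|\zeta|^{-1})=O(\epsilon)$. Then (a) would give $\nu=O(\epsilon)$, contradicting $d\ge\epsilon^{1/2}$. Likewise $B_\phi$ has no zero in the opposite sector. Together with (e) and (5.2), this shows that $G_\phi$ is holomorphic and bounded within angle $2\pi/3$ of $m$. The same holds for $G_\phi'$ within angle $2\pi/3$ of $-m$.

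Cover $\mathbb C^*$ by a bounded number of sectors of opening at most $\pi/6$. Choose the overlaps to have a fixed width and to lie at a fixed angle from $\mathbb Rm$. On each sector choose a free $\phi$ and a bounded function $G_i\in\{G_\phi,G_\phi'\}$. Arrange that one sector contains a fixed neighbourhood of $t=0$ and has $\phi=0$. On this sector use $G_0$ if $\operatorname{Re}a\ge0$, and $G'_0$ otherwise, choosing the branch of $\arg m$ accordingly.

On the overlaps, $\log(G_{i+1}/G_i)=O(\epsilon^{1/2})$. Integrate these logarithms along rays in the overlaps, against the kernel of (1.2) minus its value at a fixed point of the unit circle. This gives holomorphic functions
$$H_i=O\big(\epsilon^{1/2}(1+|\operatorname{Re}t|)\big)$$
with the same jumps. The functions $G_ie^{-H_i}$ glue to a holomorphic function on $\mathbb C^*$. It grows more slowly than $|\zeta|^{1/2}+|\zeta|^{-1/2}$, so it is constant.

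By the second half of (b), this constant has modulus $1+O(\epsilon^{1/2})$. Absorb its phase, and $\theta_0$, into $\mathsf A^o$. If $\operatorname{Re}a\ge0$, then (5.4) gives
$$\mathsf A=\mathsf A^o(1+O(\epsilon^{1/2})).$$
If also $|a|\le2$, then $|A^o|$ is at least a constant multiple of $d^{1/2}$. So the estimate for $1-\mathsf{AB}$ in (5.4) gives the required estimate for $k_0\mathsf B$. The case $\operatorname{Re}a<0$ is symmetric.

*Case 2: $a=0$ and $d>\epsilon^{1/2}$.* This follows from Case 1 by continuity.

*Case 3: $d<2\epsilon^{1/2}$.* Fix $t$. Let $X\subset\mathcal M_U$ be the set where $d\le2\epsilon^{1/2}$ and $y=y(\mathbf x)$. By (5.4), $R|q-q(\mathbf x)|=O(\epsilon^{1/2})$ on $X$. Since the Hitchin map is proper, $X$ is compact.

The functions $\mathsf A,\mathsf B$ are local holomorphic coordinates on the level sets of $y$. So their moduli attain their maxima over $X$ at points with $d=2\epsilon^{1/2}$. At those points, Cases 1 and 2 show that $\mathsf A/k_0$ and $k_0\mathsf B$ are $O(\epsilon^{1/4})$. The same bound therefore holds at $\mathbf x$. It also holds at $\mathbf x^o$, where $|u|+|v|=O(\epsilon^{1/4})$. ∎

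### 5.4. From twistor lines to metrics

By Lemma 5.1, the image of $\chi_0^o$ contains a ball of radius $R^{-k}$ about $\chi_0^o(\mathbf x^o)$, for some fixed $k$. On this ball the inverse has tame derivatives. By Proposition 5.3, the map
$$\Psi_R=(\chi_0^o)^{-1}\circ\chi_0$$
is therefore defined on $\mathcal M_{U'}$, and $\Psi_R(\mathbf x)$ is exponentially close to $\mathbf x^o$.

The map $\Psi_R$ is a local diffeomorphism that moves $q$ by an exponentially small amount. By properness of the Hitchin map, it is a finite covering over $\mathcal M^{\rm ov}_{U''}$ for any $U''\Subset U'$. After shrinking $U'$, we may thus identify both manifolds near any point with a coordinate ball in $\mathcal T$ of radius $R^{-k}$.

On this ball, $\varpi_R(1)=\varpi^o(1)=\Omega_{\mathcal T}$. Let $\omega$ and $\omega^o$ be the Kähler forms of the two structures for the complex structure of $\mathcal T$. They have the same top exterior power, since it is determined by $\Omega_{\mathcal T}$. By (1.1), they are a universal multiple of $\partial_t\varpi_R$ and $\partial_t\varpi^o$ at $t=0$. Cartan's formula gives
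$$\omega-\omega^o=d\varsigma,\qquad \varsigma=\text{const}\cdot\iota_{\dot\chi_0-\dot\chi_0^o}\,\Omega_{\mathcal T}.$$
Here $\varsigma$ is a $(1,0)$-form. By Proposition 5.3 and Cauchy's estimate in $t$, it is exponentially small in $C^0$.

Since $d\varsigma$ has type $(1,1)$, we have $\partial\varsigma=0$. On a ball, the equation $\partial f=\varsigma$ has a solution with $\sup|f|\le\text{const}\cdot\sup|\varsigma|$ [He]. Put $\mathsf u=\operatorname{Re}(if)$, and let $n$ be the complex dimension. Then $\mathsf u$ is exponentially small, and
$$\omega=\omega^o+i\partial\bar\partial\mathsf u>0,\qquad(\omega^o+i\partial\bar\partial\mathsf u)^n=(\omega^o)^n.\tag{5.5}$$

The form $\omega^o$ has tame derivatives, and its determinant is bounded away from zero. So its inverse is tame. It is also positive. Otherwise, for some $k'$, we would have $\Delta\mathsf u\ge R^{-k'}$ on a complex disc of radius $R^{-k'}$, which is impossible for exponentially small $\mathsf u$.

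Make a tame linear change of coordinates and rescale, so that $\omega^o$ is uniformly close in $C^{10}$ to the Euclidean form on the unit ball. The function $\mathsf u$ remains exponentially small.

We now apply Savin's small perturbation theorem [S]. It concerns an elliptic equation $\mathcal F(D^2\mathsf u,x)=0$ with $\mathcal F(0,x)=0$, where $\mathcal F$ is uniformly elliptic and bounded in $C^2$ near $D^2\mathsf u=0$. It states that a viscosity solution on the unit ball with sufficiently small sup norm is small in $C^{2,1/2}$ on the half ball.

Take $\mathcal F=(\omega^o+i\partial\bar\partial\mathsf u)^n/(\omega^o)^n-1$ on the positive cone, and $\mathcal F=-1$ outside it. The theorem then applies to (5.5). Schauder estimates now bound each derivative of $\mathsf u$ at the centre by a tame multiple of $\sup|\mathsf u|$.

Undoing the rescaling costs only powers of $R$. Thus $\omega-\omega^o$ is $O(e^{-cR})$ in every $C^k$, for a smaller $c>0$. The complex structure and the other two Kähler forms agree exactly. This proves Theorem C. ∎

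## References

[Al] D. Allegretti, *On the wall-crossing formula for quadratic differentials*, IMRN (2023).

[B] F. Bonahon, *Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form*, Ann. Fac. Sci. Toulouse 5 (1996).

[Ca] S. Cao, *Asymptotics of Hitchin metrics and modularity of exceptional ALG gravitational instantons*, arXiv:2611.25655.

[CNV] S. Cecotti, A. Neitzke, C. Vafa, *Twistorial topological strings and a tt\* geometry for N=2 theories in 4d*, Adv. Theor. Math. Phys. 20 (2016).

[DN] D. Dumas, A. Neitzke, *Asymptotics of Hitchin's metric on the Hitchin section*, arXiv:1802.07200.

[F] L. Fredrickson, *Exponential decay for the asymptotic geometry of the Hitchin metric*, arXiv:1810.01554.

[Fe] A. Fenyes, *A dynamical perspective on shear-bend coordinates*, arXiv:1510.05757.

[FZ] L. Fredrickson, M. Zimet, *Hyper-Kähler manifolds from Riemann–Hilbert problems I*, arXiv:2501.01675.

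[GMN1] D. Gaiotto, G. Moore, A. Neitzke, *Four-dimensional wall-crossing via three-dimensional field theory*, Comm. Math. Phys. 299 (2010).

[GMN2] D. Gaiotto, G. Moore, A. Neitzke, *Wall-crossing, Hitchin systems, and the WKB approximation*, Adv. Math. 234 (2013).

[Ha] F. Haiden, *3-d Calabi–Yau categories for Teichmüller theory*, Duke Math. J. 173 (2024).

[He] G. Henkin, *Integral representation of functions in strictly pseudoconvex domains and applications to the $\bar\partial$-problem*, Mat. Sb. 82 (1970).

[HHL] S. He, J. Horn, N. Li, *The asymptotics of the $SL_2(\mathbb C)$-Hitchin metric on the singular locus: subintegrable systems*, arXiv:2506.04957.

[Hi] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).

[HKLR] N. Hitchin, A. Karlhede, U. Lindström, M. Roček, *Hyperkähler metrics and supersymmetry*, Comm. Math. Phys. 108 (1987).

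[HM] J. Hubbard, H. Masur, *Quadratic differentials and foliations*, Acta Math. 142 (1979).

[Ho] M. Holdt, *Hyperkähler metrics on the moduli space of weakly parabolic Higgs bundles*, arXiv:2106.16017.

[HWX] Z. Huang, S. Wang, B. Xu, *Local models for special Kähler metric singularities along the discriminant locus of the $SL_2(\mathbb C)$ Hitchin base*, arXiv:2601.03761.

[L] Y. Li, *Strominger–Yau–Zaslow conjecture for Calabi–Yau hypersurfaces in the Fermat family*, Acta Math. 229 (2022).

[Ma] H. Masur, *The growth rate of trajectories of a quadratic differential*, Ergodic Theory Dynam. Systems 10 (1990).

[Mo1] T. Mochizuki, *Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces*, J. Topol. 9 (2016).

[Mo2] T. Mochizuki, *Asymptotic behaviour of the Hitchin metric on the moduli space of Higgs bundles*, preprint (2023).

[Mo3] T. Mochizuki, *Comparison of the Hitchin metric and the semi-flat metric in the rank two case*, arXiv:2407.05188.

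[MSWW] R. Mazzeo, J. Swoboda, H. Weiss, F. Witt, *Asymptotic geometry of the Hitchin metric*, Comm. Math. Phys. 367 (2019).

[MZ] H. Masur, A. Zorich, *Multiple saddle connections on flat surfaces and the principal boundary of the moduli spaces of quadratic differentials*, Geom. Funct. Anal. 18 (2008).

[N] A. Neitzke, *Notes on a new construction of hyperkähler metrics*, arXiv:1308.2198.

[Na] D. Nackan, *Interpreting the Ooguri–Vafa symplectic form à la Atiyah–Bott*, arXiv:2409.19789.

[S] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).

[T] I. Tulli, *The Ooguri–Vafa space as a moduli space of framed wild harmonic bundles*, SIGMA 21 (2025), 005; arXiv:1912.00261.
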